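\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\JS}{\mathcal Z}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[The range of the invariant in real rank zero]{The range of the Murray--von Neumann invariant for separable $\JS$-stable C*-algebras of real rank zero, not necessarily simple or finite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monoids of projections of separable $\JS$-stable C*-algebras of real rank zero are determined, with no restriction on the ideal structure. They are exactly the countable conical refinement monoids which are almost unperforated and weakly divisible. Each of them, with any dimension range, is realized by a nuclear algebra stably isomorphic to the crossed product of an AF algebra by one automorphism. This solves the realization problem for refinement monoids in the $\JS$-stable case.
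\end{abstract}

\maketitle

\noindent{\it 2020 Mathematics Subject Classification.} 46L35, 46L80, 46L55, 06F05.\\
{\it Key words and phrases.} Classification, range of the invariant, real rank zero, refinement monoid, Rokhlin property.

\section{Introduction}

A classification of C*-algebras has two halves: an isomorphism theorem, and a list of the values which the invariant takes. Elliott and Ivanescu gave both in \cite{EI} for simple inductive limits of continuous-trace algebras over the interval. Both halves are now available for unital simple separable nuclear algebras which satisfy the UCT and absorb the Jiang--Su algebra $\JS$ (see \cite{GLN} and \cite{CGSTW}). For non-elementary simple separable nuclear algebras, absorption of $\JS$ has recently been shown to be equivalent to strict comparison (\cite{EHSSTW}, \cite{OAI}, \cite{Thiel}). Simplicity was removed from the isomorphism theorem of \cite{EI} in \cite{CES}.

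This article concerns the second half, without simplicity. Here the range of the invariant has been unknown even in real rank zero. The basic invariant in that case is the monoid $V(A)$ of equivalence classes of projections, which is conical and has the refinement property. To decide which countable monoids of this kind occur is the C*-algebraic form of the \emph{realization problem}, raised for regular rings by Goodearl \cite{Goo} and surveyed in \cite{Ara}.

The known solutions treat separate families. Cancellative unperforated monoids come from AF algebras, by the theorem of Effros, Handelman and Shen \cite{EHS}. Torsion was admitted, still with cancellation, in \cite{E90} and \cite{EG}. Simple purely infinite monoids were realized by R\o rdam \cite{R95}, certain semilattices of groups by Goodearl, Pardo and Wehrung \cite{GPW}, and the monoids of graphs with Condition (K) by Ara, Moreno and Pardo \cite{AMP}. For regular rings, the finitely generated case was settled in \cite{ABP}. (This list is only a selection.) The closest general result known to me is that of Perera and R\o rdam \cite{PR}: every countable conical refinement monoid is an image of a dimension monoid with the same ideal lattice. That result gives no control of the kernel.

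The main result below, Theorem \ref{main}, solves the problem for $\JS$-stable algebras: the known necessary conditions are sufficient. The ideal lattice may be infinite, cancellation may fail, and stably finite and purely infinite subquotients may be mixed in any way.

The proof has an algebraic part and an analytic part. The algebraic part presents the given monoid $M$ as the monoid of coinvariants of an automorphism of a dimension group. First a cancellative coordinate is added to $M$ (Section \ref{sec:S}). This allows every \emph{strict} inequality to be pulled back to a finite stage of a Bratteli diagram (Section \ref{sec:frames}). Equalities cannot be pulled back, because of torsion and the failure of cancellation. They are imposed instead by an automorphism which doubles the new coordinate (Section \ref{sec:theta}).

In the analytic part this automorphism is lifted to an automorphism of an AF algebra with the Rokhlin property (Section \ref{sec:rok}). Lin's theorem on almost commuting matrices is then used to cut a self-adjoint element of the crossed product along a Rokhlin tower (Section \ref{sec:rr}). This gives real rank zero, and it also shows that the crossed product has no new classes of projections.

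Several ideas are borrowed. The use of a crossed product of an AF algebra to prescribe K-theory goes back to \cite{R95}, and the finite stage arguments are in the tradition of \cite{EHS} and \cite{PR}. The proof of Lemma \ref{basic}(5) adapts an argument for simple monoids from \cite{AGPT}. Rokhlin automorphisms of stable AF algebras were studied in \cite{EK}, and our way of using the central sequence algebra follows \cite{BS}. That a decomposition into two finite-dimensional pieces yields real rank zero was shown by Jaime and Willett \cite{JW}.

The last section compares the class of monoids obtained with the earlier classes, and records what is not covered.

\section{The invariant}

All monoids are commutative, and $x\le y$ means that $y=x+z$ for some $z$. A monoid $M$ is \emph{conical} if $x+y=0$ implies $x=y=0$. It has \emph{refinement} if, whenever $x_1+x_2=y_1+y_2$, there are $z_{ij}$ with $x_i=z_{i1}+z_{i2}$ and $y_j=z_{1j}+z_{2j}$. The same then holds for longer sums, and any finite number of decompositions of one element have a common refinement.

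\begin{definition}
A conical refinement monoid $M$ will be called \emph{pure} if it is
\begin{enumerate}
\item almost unperforated: $mx\le ny$ with $m>n\ge1$ implies $x\le y$;
\item weakly divisible: every element is of the form $2a+3b$.
\end{enumerate}
A \emph{scale} in $M$ is a non-empty, hereditary, upward directed subset which generates $M$.
\end{definition}

The invariant of a C*-algebra $A$ is the pair $(V(A),\Sigma(A))$. Its stable part $V(A)$ is the monoid of Murray--von Neumann classes of projections in $A\otimes\mathbb K$. Its non-stable part is the dimension range $\Sigma(A)$, the set of classes of projections in $A$. In real rank zero, $V(A)$ determines the ideal lattice and the ordered $K_0$-groups of all ideals and quotients.

\begin{prop}\label{nec}
If $A$ is separable, $\JS$-stable and of real rank zero, then $V(A)$ is countable and pure, and $\Sigma(A)$ is a scale.
\end{prop}

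\begin{proof}
Clearly $V(A)$ is countable and conical. It has refinement by \cite{AGOP}, and it is almost unperforated by \cite{R04}. For a projection $p$, the corner $p(A\otimes\mathbb K)p$ is $\JS$-stable, and so has no characters. By \cite{PR}, a unital algebra of real rank zero without characters receives a unital homomorphism from a finite direct sum of matrix algebras of orders at least two. Hence $[p]=2a+3b$. Finally, $\Sigma(A)$ is a scale because $A$ has an approximate unit of projections \cite{BP} and $V(A)$ has refinement.
\end{proof}

An \emph{ideal} of $M$ is a hereditary submonoid. The ideal generated by $x$ will be called the \emph{support} of $x$:
\[
\supp x=\{y\mid y\le nx\text{ for some }n\}.
\]
In a refinement monoid the sum of two ideals is an ideal, and the ideals form a distributive lattice. The supports form a distributive semilattice $L(M)$, which determines this lattice.

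A \emph{dimension monoid} is the positive cone of a countable dimension group. Equivalently \cite{EHS}, it is the inductive limit of a sequence of monoids $\N^k$.

\section{The results}

\begin{theorem}\label{main}
Let $M$ be a monoid and let $\Sigma\subseteq M$. The following are equivalent.
\begin{enumerate}
\item $(M,\Sigma)\cong(V(A),\Sigma(A))$ for a separable $\JS$-stable C*-algebra $A$ of real rank zero.
\item $M$ is countable and pure, and $\Sigma$ is a scale.
\item Statement \textup{(1)} holds with $A$ a full hereditary sub-C*-algebra of $B\rtimes_\alpha\Z$, where $B$ is a stable AF algebra.
\end{enumerate}
The algebra in \textup{(3)} is nuclear, and it can be chosen so that all its ideals and quotients satisfy the UCT. If $\Sigma=\{x\mid x\le e\}$, it can also be chosen unital with $[1]=e$.
\end{theorem}

The algebraic part of the proof is the following structure theorem.

\begin{theorem}\label{alg}
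Let $M$ be a countable pure monoid. There are a weakly divisible dimension monoid $N$, an automorphism $\theta$ of $N$, and a surjective homomorphism $\pi\colon N\to M$ whose kernel congruence is generated by the relations $\theta(w)\sim w$, $w\in N$.
\end{theorem}

Unital C*-algebras of real rank zero are exchange rings \cite{AGOP}. Thus Theorem \ref{main} has the following immediate consequences.

\begin{corollary}
Every countable pure monoid with an order unit is the monoid of finitely generated projective modules over an exchange ring.
\end{corollary}

\begin{corollary}
Every separable $\JS$-stable C*-algebra of real rank zero has the same invariant as a nuclear one satisfying the UCT.
\end{corollary}

\section{Strict inequalities in pure monoids}

Let us write $x\prec y$ if $y=x+z$ with $\supp z=\supp y$. Note that $x'\le x\prec y\le y'$ implies $x'\prec y'$.

\begin{lemma}\label{basic}
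Let $M$ be a pure monoid.
\begin{enumerate}
\item Given $x$ and $k\ge1$, one can write $x=ka+(k+1)b$ with $\supp a=\supp b=\supp x$. Then $y=a+b$ satisfies $ky\prec x\prec(k+1)y$.
\item $x\prec y$ if and only if $mx\le ny$ for some $m>n\ge1$.
\item If $x+c\prec y+c$ and $c\in\supp y$, then $x\prec y$.
\item If $x\in\supp z_i$ for finitely many elements $z_i$, and $k\ge1$, then there is $y$ with $\supp y=\supp x$ and $ky\prec z_i$ for all $i$.
\item If $a+c=b+c$ and $c\in\supp a=\supp b$, then $a=b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Iterating weak divisibility, write $x=\sum m_ix_i$ with all $m_i>k^2+k$. Each $m_i$ equals $ks_i+(k+1)t_i$ for some $s_i,t_i\ge1$. Put $a=\sum s_ix_i$ and $b=\sum t_ix_i$.

(2) If $y=x+z$ and $x\le nz$, then $(n+1)x\le ny$. Conversely, let $mx\le ny$ with $m>n$. Choose $k$ with $m(k-1)>n(k+1)$, and $y_0$ with $ky_0\le y\le(k+1)y_0$. Then
\[
m(k-1)\,x\le n(k+1)\cdot(k-1)y_0 .
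\]
Hence $x\le(k-1)y_0\prec y$.

(3) We have $y+c=x+z+c$ with $\supp z=\supp y$. By induction, $ky+c=kx+kz+c$ for all $k$. Choose $C\ge1$ with $x\le Cz$ and $c\le Cy$. For $k=C(C+1)$ we obtain $(k+C+1)x\le(k+C)y$, and (2) applies.

(4) Let $x\le Cz_i$ for all $i$. By (1) there is $y$ with $\supp y=\supp x$ and $(kC+1)y\le x$. Then $(kC+1)ky\le kCz_i$, and (2) applies.

(5) By (4), choose $y$ with $\supp y=\supp a$, $4y\prec a$ and $4y\prec b$. By refinement, $c$ is a sum of elements below $y$. These may be cancelled one at a time, as we shall only use $4y\prec a$ and $4y\prec b$. So assume that $c\le y$.

Write $a=y+a'$ and $b=y+b'$. Refining the equation $a'+(y+c)=b'+(y+c)$ gives
\[
a'=d+a_1,\qquad b'=d+b_1,\qquad y+c=a_1+c_1=b_1+c_1 .
\]
Now $2y+2y\prec a\le(y+d)+2y$, so that $2y\prec y+d$ by (3). Since $c_1\le2y$, we may write $y+d=e+c_1$. Then $a=e+c_1+a_1=e+c_1+b_1=b$.
\end{proof}

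\section{Adding a cancellative coordinate to the invariant}\label{sec:S}

From here to the end of Section \ref{sec:theta}, $M$ is a countable pure monoid.

By a theorem of Bergman (see \cite{GW}, Theorem 5.2), every countable distributive semilattice with zero is isomorphic to $L(D)$ for some dimension monoid $D$. Choose $D$ with $L(D)\cong L(M)$, and use this isomorphism to identify the ideals of $D$ with those of $M$. Tensoring with $\Q$, we may suppose that $D$ is the positive cone of a rational vector space. In particular, $D$ is pure and cancellative. Define
\[
S=\{(x,d)\in M\times D\mid \supp x=\supp d\},
\]
and write $\supp\xi$ for the common support of the coordinates of $\xi\in S$.

\begin{prop}\label{S}
The monoid $S$ is countable and pure. Moreover:
\begin{enumerate}
\item $\xi$ lies in the ideal generated by $\eta$ if and only if $\supp\xi\subseteq\supp\eta$, and $\xi\prec\eta$ if and only if this holds in both coordinates;
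\item $\xi+\gamma\prec\eta+\gamma$ implies $\xi\prec\eta$, for every $\gamma\in S$;
\item if $\xi+\zeta=\xi+\zeta'$ and $\supp\xi\subseteq\supp\zeta$, then $\zeta=\zeta'$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\xi\prec\eta$ in both coordinates. Then $\eta=\xi+\zeta$, where both coordinates of $\zeta$ have support $\supp\eta$, so that $\zeta\in S$. If $\supp\xi\subseteq\supp\eta$, this remark applies to $\xi$ and a multiple of $\eta$. Statement (1) follows. Almost unperforation now follows from Lemma \ref{basic}(2), and weak divisibility from Lemma \ref{basic}(1). Clearly $S$ is countable and conical.

To prove refinement, let $\xi_1+\xi_2=\eta_1+\eta_2$. Choose refinements $(x_{ij})$ in $M$ and $(d_{ij})$ in $D$, with supports $X_{ij}$ and $Y_{ij}$. We shall alter them so that the supports agree. Put $U_i=\supp\xi_i$, $V_j=\supp\eta_j$ and $I=U_1\cap U_2\cap V_1\cap V_2$. By distributivity,
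\[
U_1\cap V_1=X_{11}+(X_{12}\cap X_{21}),\qquad I=(X_{11}\cap X_{22})+(X_{12}\cap X_{21}).
\]
Hence $Y_{11}\subseteq X_{11}+I$. The same holds for the other entries, and with $X$ and $Y$ interchanged. As all these supports are singly generated, there is $W\in L(M)$ with $W\subseteq I$ and
\[
X_{ij}+W=Y_{ij}+W\quad\text{for all }i,j.
\]
Write $W=W'+W''$ in $L(M)$, with $W'\subseteq X_{11}\cap X_{22}$ and $W''\subseteq X_{12}\cap X_{21}$. By Lemma \ref{basic}(4), there are $w'$ and $w''$, with supports $W'$ and $W''$, such that
\[
x_{11}=x_{11}^0+w',\quad x_{22}=x_{22}^0+w',\quad x_{12}=x_{12}^0+w'',\quad x_{21}=x_{21}^0+w'',
\]
where $\supp x_{ij}^0=X_{ij}$. The matrix
\[
\begin{pmatrix}x_{11}^0+w''&x_{12}^0+w'\\ x_{21}^0+w'&x_{22}^0+w''\end{pmatrix}
\]
has the same row and column sums as $(x_{ij})$, and its entries have supports $X_{ij}+W$. Alter $(d_{ij})$ in the same way. The two new matrices together form a refinement in $S$.

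In (2), cancellation in $D$ shows that the second coordinate of $\eta$ dominates an element with support $\supp(\eta+\gamma)$. Thus $\supp\gamma\subseteq\supp\eta$, and Lemma \ref{basic}(3) applies. In (3), the second coordinates of $\zeta$ and $\zeta'$ agree. Hence so do their supports, and Lemma \ref{basic}(5) applies.
\end{proof}

Statement (2) is the reason for introducing $S$. It can fail in $M$, for instance when $M$ has non-zero properly infinite elements.

\section{Pulling back of strict inequalities to the finite stages}\label{sec:frames}

\begin{definition}
A \emph{frame} is a finite set $E$ together with a labelling $\ell\colon E\to S\setminus\{0\}$, extended additively to the free monoid $\N E$. A \emph{move} changes a frame in one of three ways.
\begin{enumerate}
\item[(a)] Adjoin a new generator with any non-zero label.
\item[(b)] Given $\ell(e)=\xi'+\xi''$ with $\xi',\xi''\ne0$, replace $e$ by new generators $e',e''$ with labels $\xi',\xi''$, and set $e=e'+e''$.
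\item[(c)] Given distinct generators $e,f$ and an equation $\ell(e)=\zeta+\ell(f)$ with $\supp\zeta=\supp\ell(e)$, replace $e$ by a new generator $e'$ with label $\zeta$, and set $e=e'+f$.
\end{enumerate}
\end{definition}

Each move embeds the old free monoid in the new one and preserves labels. We shall identify elements with their images.

\begin{lemma}\label{split}
Let $w\in\N E$ and $\ell(w)=\sum_j\xi_j$. After finitely many moves of type \textup{(b)}, affecting only the generators which occur in $w$, one has $w=\sum_jw_j$ with $\ell(w_j)=\xi_j$.
\end{lemma}

\begin{proof}
Write $w=\sum_ke_k$, repeating generators according to their multiplicity. Refinement gives $\xi_{kj}$ with $\ell(e_k)=\sum_j\xi_{kj}$ and $\xi_j=\sum_k\xi_{kj}$. For each generator $e$ this provides finitely many decompositions of $\ell(e)$. Split $e$ according to a common refinement of them, omitting zero terms. Then $e_k=\sum_jw_{kj}$ with $\ell(w_{kj})=\xi_{kj}$, and we take $w_j=\sum_kw_{kj}$.
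\end{proof}

\begin{lemma}\label{shen}
Let $u,v\in\N E$ and $\ell(u)\prec\ell(v)$. After finitely many moves one has $u\le v$.
\end{lemma}

\begin{proof}
By Proposition \ref{S}(2) we may remove the common part of $u$ and $v$. So assume that
\[
u=\sum_im_ie_i\ne0,\qquad v=\sum_jn_jf_j,
\]
where the generators $e_i,f_j$ are all distinct and the coefficients are positive. Let $n$ be a common multiple of the $n_j$, and put $c_j=n/n_j$. Choose $q\ge1$ with $(q+1)\ell(u)\le q\,\ell(v)$, and then $K$ such that
\[
n\text{ divides }K+1,\qquad (q+1)K^2>q(K+1)^2 .
\]

\noindent\textbf{Step 1. Making $u$ almost divisible by $n$.}
By Lemma \ref{basic}(1), write $\ell(e_i)=K\alpha_i+(K+1)\beta_i$, where $\alpha_i$ and $\beta_i$ have the same support as $\ell(e_i)$. Adjoin a generator $g_i$ with label $\alpha_i+\beta_i$. By $K$ moves of type (c) we obtain $e_i=Kg_i+b_i$, where $b_i$ is a generator with label $\beta_i$. One more such move gives $g_i=a_i+b_i$. Hence $Kg_i\le e_i\le(K+1)g_i$. The element
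\[
w=\frac{K+1}{n}\sum_im_ig_i
\]
involves none of the $f_j$, and it satisfies $u\le nw$ and $Knw\le(K+1)u$.

\noindent\textbf{Step 2. Distributing $w$ among the $f_j$.}
Choose $\eta_j\in S$ with
\[
Kc_j\eta_j\prec\ell(f_j)\le(Kc_j+1)\eta_j .
\]
Then $\ell(v)\le(K+1)n\sum_j\eta_j$. Combining the inequalities, we get
\[
(q+1)K^2n\,\ell(w)\le qK(K+1)\,\ell(v)\le q(K+1)^2n\sum_jK\eta_j .
\]
By almost unperforation, $\ell(w)\le\sum_jK\eta_j$. Therefore $\ell(w)=\sum_j\xi_j$ with $\xi_j\le K\eta_j$. By Lemma \ref{split} we may arrange that $w=\sum_jw_j$ with $\ell(w_j)=\xi_j$, without affecting the $f_j$.

\noindent\textbf{Step 3. Subtracting.}
We have $\ell(c_jw_j)\prec\ell(f_j)$. The generators occurring in $c_jw_j$ can therefore be subtracted from $f_j$, one at a time, by moves of type (c). After this, $c_jw_j\le f_j$ for every $j$, and so
\[
u\le nw=\sum_jn_jc_jw_j\le v.\qedhere
\]
\end{proof}

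\begin{prop}\label{N}
Suppose that $M\ne0$. There is a sequence of frames $\emptyset=E_0,E_1,\dots$, each obtained from the preceding one by a move, such that the dimension monoid $N_0=\bigcup_n\N E_n$ has the following properties.
\begin{enumerate}
\item Each non-zero element of $S$ is the label of infinitely many generators introduced by moves of type \textup{(a)}.
\item If $\ell(w)=\xi'+\xi''$, then $w=w'+w''$ with $\ell(w')=\xi'$ and $\ell(w'')=\xi''$.
\item If $\ell(v)=\ell(u)+\zeta$ with $\supp\zeta=\supp\ell(v)$, then $v=u+w$ with $\ell(w)=\zeta$.
\end{enumerate}
Moreover, $N_0$ is weakly divisible.
\end{prop}

\begin{proof}
Each frame gives rise to countably many instances of (1), of (2), and of the implication $\ell(u)\prec\ell(v)\Rightarrow u\le v$. By Lemmas \ref{split} and \ref{shen}, each instance can be fulfilled by finitely many moves, starting from any later frame. It then remains fulfilled. A diagonal enumeration takes care of all the instances. In (3) we thus obtain $v=u+w$, and $\ell(w)=\zeta$ by Proposition \ref{S}(3).

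Given $v\in N_0$, use Lemma \ref{basic}(1) and property (1) to find $w$ with $2\ell(w)\prec\ell(v)\prec3\ell(w)$. By (3), $v=2w+b$ and $3w=v+a$ for some $a,b$. Cancellation gives $w=a+b$, and so $v=2a+3b$.
\end{proof}

\section{Getting the equalities from an automorphism}\label{sec:theta}

\begin{proof}[Proof of Theorem \ref{alg}]
We may assume that $M\neq0$. Let $N_0$ be as in Proposition \ref{N}, and write
\[
\ell(w)=(\pi(w),\omega(w))\in M\times D .
\]
The homomorphism $\pi$ is surjective. Let $\lambda$ be the automorphism $(x,d)\mapsto(x,2d)$ of $S$.

\noindent\textbf{Step 1. Close pairs.}
Call a pair $(u,v)$ of non-zero elements of $N_0$ \emph{close} if
\[
\pi(u)=\pi(v),\qquad \omega(u)\prec\omega(v)\prec2\omega(u).
\]
For such a pair, $d=\omega(v)-\omega(u)$ has the same support as $\ell(u)$, and $d\prec\omega(u)$. Choose $y\prec\pi(u)$ with this support as well. There are countably many close pairs. By Proposition \ref{N}(1), we can assign to each of them its own generator $g$, introduced by a move of type (a), with $\ell(g)=(y,d)$.

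Since $\ell(g)\prec\ell(u)$, we have $u=u'+g$ for some $u'\in N_0$. Then $\ell(v)=\ell(u')+(y,2d)$. Another application of Proposition \ref{N}(3) gives $g^*\in N_0$ with
\begin{equation}\label{swap}
u=u'+g,\qquad v=u'+g^*,\qquad \ell(g^*)=\lambda(\ell(g)).
\end{equation}

\noindent\textbf{Step 2. The endomorphism.}
We define a homomorphism $\theta\colon N_0\to N_0$ with $\ell\circ\theta=\lambda\circ\ell$, by extending it from $\N E_n$ to $\N E_{n+1}$ for each $n$.

Suppose that the move is of type (a), with new generator $g$. If $g$ was assigned to a close pair, put $\theta(g)=g^*$. Otherwise let $\theta(g)$ be any element with label $\lambda(\ell(g))$.

If the move is of type (b), Proposition \ref{N}(2) splits $\theta(e)$ into two summands with labels $\lambda(\xi')$ and $\lambda(\xi'')$. Take these as $\theta(e')$ and $\theta(e'')$.

If the move is of type (c), then $\ell(\theta(e))=\lambda(\zeta)+\ell(\theta(f))$. Proposition \ref{N}(3) gives an element $\theta(e')$ with label $\lambda(\zeta)$ such that $\theta(e)=\theta(e')+\theta(f)$.

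\noindent\textbf{Step 3. The coinvariants.}
Let $\sim$ be the congruence on $N_0$ generated by $\theta(w)\sim w$. Since $\pi\circ\theta=\pi$, congruent elements have the same image in $M$. By \eqref{swap}, the two members of a close pair are congruent.

Now let $\pi(u)=\pi(v)=x$. If $x=0$, then $u=v=0$. Otherwise $d=\omega(u)$ and $d'=\omega(v)$ have the same support, so $d\le Cd'$ and $d'\le Cd$ for some integer $C\ge1$. Put $k=4C$ and
\[
d_j=\Big(1-\frac jk\Big)d+\frac jk\,d',\qquad0\le j\le k .
\]
Both $d$ and $d'$ are at most $Cd_j$. Hence $d_{j+1}\le\frac54d_j$ and $d_j\le\frac54d_{j+1}$. Choose $u_j$ with label $(x,d_j)$, taking $u_0=u$ and $u_k=v$, and choose $v_j$ with label $(x,\frac32d_j)$. The pairs $(u_j,v_j)$ and $(u_{j+1},v_j)$ are close. Therefore $u\sim v$.

\noindent\textbf{Step 4. The automorphism.}
Let $N$ be the limit of the sequence $N_0\to N_0\to\cdots$ in which every map is $\theta$. It is a weakly divisible dimension monoid. The map $\theta$ induces an automorphism of $N$, and $\pi$ induces a $\theta$-invariant surjection $N\to M$. Each element of $N$ is carried by a power of $\theta$ into the image of the first copy of $N_0$. The assertion about the kernel thus follows from Step 3.
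\end{proof}

\section{The Existence Theorem for Rokhlin automorphisms}\label{sec:rok}

For a separable C*-algebra $B$, put $B_\infty=\ell^\infty(B)/c_0(B)$, and let
\[
\mathcal F(B)=(B_\infty\cap B')/\mathrm{Ann}(B)
\]
be the central sequence algebra \cite{Kir}. Here $\mathrm{Ann}(B)$ consists of the elements of $B_\infty$ which annihilate $B$ on both sides. The algebra $\mathcal F(B)$ is unital. An automorphism $\alpha$ of $B$ induces an automorphism of $\mathcal F(B)$, also written $\alpha$.

\begin{definition}
The automorphism $\alpha$ has the \emph{Rokhlin property} if, for every $k\ge2$, there are projections $e_0,\dots,e_{k-1},e_0',\dots,e_k'$ in $\mathcal F(B)$ with sum $1$ such that
\[
\alpha(e_i)=e_{i+1}\quad(i<k-1),\qquad\alpha(e_i')=e_{i+1}'\quad(i<k).
\]
\end{definition}

\begin{theorem}\label{rok}
Let $\theta$ be an automorphism of a weakly divisible dimension monoid $N$. There is a stable AF algebra $B$ with $V(B)=N$, and an automorphism of $B$ with the Rokhlin property which induces $\theta$.
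\end{theorem}

\begin{proof}
By \cite{EHS} and \cite{E76}, there is an increasing union $B_0$ of finite-dimensional C*-algebras whose completion $B$ is stable, with $V(B_0)=N$, and there is an automorphism of $B_0$ inducing $\theta$.

\noindent\textbf{Step 1. One pair of towers.}
Let $\alpha$ be any automorphism of $B_0$ inducing $\theta$, let $F\subseteq B_0$ be a finite-dimensional sub-C*-algebra, and let $k\ge2$. We shall find orthogonal projections $e_0,\dots,e_{k-1},e_0',\dots,e_k'\in B_0$ which commute with $F$ and whose sum dominates $1_F$. We shall also find a unitary $w$ in the unitization of $B_0$, commuting with $F$, such that $\alpha'=\mathrm{Ad}\,w\circ\alpha$ satisfies
\begin{equation}\label{tower}
\alpha'(e_i)1_F=e_{i+1}1_F\quad(i<k-1),\qquad\alpha'(e_i')1_F=e_{i+1}'1_F\quad(i<k).
\end{equation}

Choose finite-dimensional algebras $F_1,F_2\subseteq B_0$ such that $F_1$ contains $F$ and $\alpha^{-1}(F)$, and $F_2$ contains $\alpha^{-j}(F_1)$ for $0\le j\le2k$. The monoid $V(F_2)$ is free and $N$ is pure. So Lemma \ref{basic}(1) gives an additive map $f\colon V(F_2)\to N$ with
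\[
kf(q)\le[q]\le(k+1)f(q)
\]
for all projections $q\in F_2$. The maps $f_j(q)=\theta^j(f(\alpha^{-j}(q)))$, $0\le j\le 2k$, are additive on $V(F_1)$ and satisfy the same inequalities. Put
\[
s_i(q)=\sum_{j=i}^{i+k}f_j(q)-[q]\quad(0\le i<k),\qquad
s_i'(q)=[q]-\sum_{j=i}^{i+k-1}f_j(q)\quad(0\le i\le k).
\]
These elements belong to $N$, since $N$ is unperforated. When they are all added, the two double sums cancel and we obtain
\[
\sum_is_i(q)+\sum_is_i'(q)=[q].
\]

Decompose one minimal projection of each summand of $F_1$ according to this equation, and transport the pieces by matrix units. This gives projections $e_i,e_i'$ commuting with $F_1$, with sum $1_{F_1}$, such that $[qe_i]=s_i(q)$ and $[qe_i']=s_i'(q)$ for projections $q\in F_1$.

The projections $\alpha(e_i)$ and $\alpha(e_i')$ commute with $F$. For a projection $q\in F$ and $i<k-1$,
\[
[q\,\alpha(e_i)]=\theta(s_i(\alpha^{-1}(q)))=s_{i+1}(q)=[q\,e_{i+1}],
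\]
and similarly for the second tower. Let $q$ be a minimal projection of $F$. Since $N$ is cancellative, there is a unitary of $qB_0q$ carrying $q\alpha(e_i)$ to $qe_{i+1}$ for all $i<k-1$, and $q\alpha(e_i')$ to $qe'_{i+1}$ for all $i<k$. Choose one such $q$ in each summand of $F$, transport these unitaries by matrix units, and add $1-1_F$. The result is the required unitary $w$.

\noindent\textbf{Step 2. Passing to the limit.}
Start with any $\alpha_0$ inducing $\theta$, and let $(k_n)$ take each value $k\ge2$ infinitely often. Apply Step 1 to $\alpha_{n-1}$, $F^{(n)}$ and $k_n$, obtaining $\alpha_n$ and a finite set $T_n$ of projections. Here the algebras $F^{(n)}$ are chosen inductively, increasing and with union $B_0$, so that $F^{(n+1)}$ contains $\alpha_n(F^{(n)}\cup T_n)$.

The unitary used at stage $m$ commutes with $F^{(m)}$. Hence $\alpha_m^{-1}=\alpha_n^{-1}$ on $F^{(n+1)}$ for $m\ge n$, and consequently $\alpha_m=\alpha_n$ on $F^{(n)}\cup T_n$. The sequence $(\alpha_n)$ therefore converges to an automorphism $\alpha$ of $B$ which induces $\theta$. It satisfies \eqref{tower} for $T_n$ and $F^{(n)}$, for every $n$. The sets $T_n$ with $k_n=k$ define the required projections in $\mathcal F(B)$.
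\end{proof}

\section{Real rank zero of the crossed product}\label{sec:rr}

We shall use Lin's theorem \cite{Lin}: for every $\delta>0$ there is $\eta>0$ such that any two self-adjoint contractive matrices, of any order, whose commutator has norm less than $\eta$, are within $\delta$ of two commuting self-adjoint matrices.

\begin{lemma}\label{cut}
Given $\epsilon>0$ and $r\ge1$, there is $n>2r$ with the following property. Let $C$ be a unital AF algebra, and let $x\in M_n(C)$ be a self-adjoint contraction with $x_{ij}=0$ for $|i-j|>r$. Let $E$ and $E'$ be the projections onto the first $r$ and the last $r$ coordinates. Then there is a projection $p\in M_n(C)$ with
\[
E\le p\le1-E',\qquad\|[p,x]\|<\epsilon .
\]
\end{lemma}

\begin{proof}
Let $h$ be the scalar diagonal matrix whose first $r$ entries are $0$, whose last $r$ entries are $1$, and which increases linearly in between. Each of the $2r+1$ diagonals of $x$ has norm at most one, and so
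\[
\|[h,x]\|\le\frac{r(2r+1)}{n-2r}.
\]
Fix $\delta>0$. Approximate $x$ in $M_n(F)$, for a unital finite-dimensional algebra $F\subseteq C$, and apply Lin's theorem. If $n$ is large, depending only on $r$ and $\delta$, we obtain commuting self-adjoint elements $h',x'\in M_n(F)$ within $\delta$ of $h,x$.

Let $p'$ be the spectral projection of $h'$ for $(-\infty,\frac12]$. Then $\|[p',x]\|\le2\delta$. Since $hE=0$ and $hE'=E'$, we also have $\|(1-p')E\|\le2\delta$ and $\|p'E'\|\le2\delta$. Thus
\[
E+(1-E-E')p'(1-E-E')
\]
differs from $p'$ by at most a fixed multiple of $\delta$. For small $\delta$, its spectral projection for $(\frac12,\infty)$ has the required properties.
\end{proof}

\begin{theorem}\label{rr}
Let $B$ be a stable AF algebra, let $\alpha$ be an automorphism of $B$ with the Rokhlin property, and put $A=B\rtimes_\alpha\Z$. Then $A$ has real rank zero, and every projection of $A$ has its class in the image of $V(B)\to V(A)$.
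\end{theorem}

\begin{proof}
We may assume that $B\ne0$. Let $u$ denote the canonical unitary multiplier. Consider a self-adjoint contraction of the form
\[
a=\sum_{|l|\le r}b_lu^l,\qquad b_l\in B,\quad r\ge1 .
\]
Let $\epsilon>0$. We shall approximate $a$ within $4\epsilon$ by an element $\sum t_iq_i$, where the $t_i$ are real and the $q_i$ are orthogonal projections of $A$, each equivalent to a projection of $B$. This gives real rank zero. It also gives the second assertion, since a projection close to $\sum t_iq_i$ is equivalent to a sum of some of the $q_i$.

\noindent\textbf{Step 1. Making the towers exact.}
Multiplication defines an equivariant homomorphism $B\otimes\mathcal F(B)\to B_\infty$, and hence a homomorphism
\[
\Psi\colon\hat A=(B\otimes\mathcal F(B))\rtimes_{\alpha\otimes\alpha}\Z\longrightarrow A_\infty .
\]
On the subalgebra $A=(B\otimes1)\rtimes\Z$ this is the constant embedding.

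It is enough to approximate $a$ within $3\epsilon$ in $\hat A$, using orthogonal projections each of which is equivalent to a projection of $B\otimes\mathcal F(B)$. Indeed, their images under $\Psi$ lift to sequences of orthogonal projections of $A$. Projections of $B_\infty$ lift to sequences of projections of $B$, and the equivalences lift at all but finitely many indices. A late term of these sequences gives the approximation in $A$.

Choose $n$ by Lemma \ref{cut}, put $k=3n$, and let $e_i,e_i'$ be the corresponding Rokhlin projections. They are multipliers of $\hat A$ which commute with $B$. Put $f_j=\alpha^j(e_0+e_0')$ for $j\in\Z$. Since $\alpha(1)=1$,
\begin{equation}\label{roof}
f_0=e_0+e_0'=\alpha^k(e_0)+\alpha^{k+1}(e_0').
\end{equation}
Also, $f_if_j=0$ whenever $0<|i-j|<k$.

\noindent\textbf{Step 2. Two AF subalgebras.}
Let $B^+$ be the unitization of $B$. The formula
\[
(b_{ij})\longmapsto\sum_{-n\le i,j<n}u^ib_{ij}f_0u^{-j}
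\]
defines an embedding of $M_{2n}(B^+)$ in the multiplier algebra of $\hat A$. Let $C_1^+$ be its image, and let $C_1\subseteq\hat A$ be the image of $M_{2n}(B)$. For $-n\le i,j<n$ we have
\[
f_iaf_j=u^i\alpha^{-i}(b_{i-j})f_0u^{-j},
\]
where $b_l=0$ for $|l|>r$. Thus the compression of $a$ to these $2n$ levels belongs to $C_1$, and it is a band matrix as in Lemma \ref{cut}.

In the same way, the towers $(e_i)$ and $(e_i')$ define a unital homomorphism on $M_k(B^+)\oplus M_{k+1}(B^+)$. Let $C_2^+$ be its image, and let $C_2\subseteq\hat A$ be the image of $M_k(B)\oplus M_{k+1}(B)$.

Both $C_1$ and $C_2$ are AF. Since $B$ is stable, each of their projections is equivalent to a projection of $B\otimes\mathcal F(B)$.

\noindent\textbf{Step 3. Cutting on both sides of the base.}
Put $Q_+=\sum_{0\le j<n}f_j$ and $Q_-=\sum_{-n\le j<0}f_j$. Apply Lemma \ref{cut} to $Q_+aQ_+$ and to $Q_-aQ_-$, taking the complementary projection in the second case. We obtain projections $p_\pm\in Q_\pm C_1^+Q_\pm$ with $\|[p_\pm,Q_\pm aQ_\pm]\|<\epsilon$ and
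\[
\sum_{0\le j<r}f_j\le p_+\le\sum_{0\le j<n-r}f_j,\qquad
\sum_{-r\le j<0}f_j\le p_-\le\sum_{-n+r\le j<0}f_j .
\]
Put $P=p_++p_-\in C_1^+$. The first expression for $f_0$ in \eqref{roof} shows that $p_+\in C_2^+$, and the second shows that $p_-\in C_2^+$. So $P\in C_2^+$ as well.

As $a$ moves each level by at most $r$, we have $p_+a=p_+a\sum_{-r\le j<n}f_j$. The levels $f_{-r},\dots,f_{-1}$ lie under $P$. Hence
\[
p_+a(1-P)=p_+(Q_+aQ_+)(Q_+-p_+),
\]
and this has norm less than $\epsilon$. The same argument applies to $p_-$. It follows that
\[
\|a-PaP-(1-P)a(1-P)\|=\|Pa(1-P)\|<2\epsilon .
\]

\noindent\textbf{Step 4. The two pieces.}
By Step 2, $PaP\in PC_1P$. Next, since $P\ge\sum_{-r\le j<r}f_j$, we have
\[
1-P\le R,\qquad\text{where }R=\sum_{r\le i<k-r}e_i+\sum_{r\le i\le k-r}e_i' .
\]
A level occurring in $R$ stays inside its own tower when moved by at most $r$. Thus $aR\in C_2$, and so $(1-P)a(1-P)\in(1-P)C_2(1-P)$.

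The algebras $PC_1P$ and $(1-P)C_2(1-P)$ are orthogonal. They are hereditary in $C_1$ and $C_2$ respectively, and so have real rank zero. Approximate the two pieces within $\epsilon$ by self-adjoint elements of these algebras with finite spectrum. The sum is within $3\epsilon$ of $a$ and has the form required in Step 1.
\end{proof}

\section{The range of the invariant}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (3)$\Rightarrow$(1) is trivial, and (1)$\Rightarrow$(2) is Proposition \ref{nec}. Assume (2), and take $N$, $\theta$ and $\pi$ from Theorem \ref{alg}.

\noindent\textbf{Step 1. The algebra.}
Let $(B_1,\alpha_1)$ be given by Theorem \ref{rok}. Since $N$ is weakly divisible, the relative commutant of each unital finite-dimensional subalgebra of a unital corner of $B_1$ receives a unital homomorphism from $M_2\oplus M_3$. So these corners are approximately divisible, and hence $\JS$-stable \cite{TW08}. By \cite{TW07}, $B_1$ is $\JS$-stable, and the first factor embedding $B_1\to B_1\otimes\JS$ is approximately unitarily equivalent to an isomorphism. Therefore
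\[
B=B_1\otimes\JS\otimes\mathbb K
\]
is a stable AF algebra with $V(B)=N$, and $\alpha=\alpha_1\otimes\mathrm{id}\otimes\mathrm{id}$ induces $\theta$.

The automorphism $\alpha$ has the Rokhlin property: tensor the towers for $\alpha_1$ with $1_{\JS}$ and with an approximate unit of projections for $\mathbb K$. The algebra
\[
A_0=B\rtimes_\alpha\Z=(B_1\rtimes_{\alpha_1}\Z)\otimes\JS\otimes\mathbb K
\]
is separable, nuclear, stable and $\JS$-stable. By Theorem \ref{rr}, it has real rank zero and the map $\iota\colon N\to V(A_0)$ is surjective.

\noindent\textbf{Step 2. The stable part of the invariant.}
We show that $\iota$ and $\pi$ have the same kernel congruence, so that $V(A_0)\cong M$. Since $\iota\circ\theta=\iota$, Theorem \ref{alg} shows that $\pi(x)=\pi(y)$ implies $\iota(x)=\iota(y)$.

Conversely, let $p,q\in B$ be projections which are equivalent in $A_0$. Put $U=\supp\pi([p])$, and let $J$ be the ideal of $B$ with $V(J)=\pi^{-1}(U)$. It is $\alpha$-invariant and contains $p$. Therefore $q\in(J\rtimes\Z)\cap B=J$, that is, $\pi([q])\in U$. By symmetry, $\supp\pi([q])=U$.

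The projections $p$ and $q$ are equivalent in $J\rtimes\Z$. By the Pimsner--Voiculescu sequence \cite{PV}, $[p]-[q]\in(1-\theta)K_0(J)$. So there are $g_1,g_2\in V(J)$ with
\[
[p]+\theta(g_1)+g_2=[q]+g_1+\theta(g_2).
\]
Applying $\pi$ gives $\pi([p])+c=\pi([q])+c$, where $c=\pi(g_1+g_2)\in U$. By Lemma \ref{basic}(5), $\pi([p])=\pi([q])$.

\noindent\textbf{Step 3. The non-stable part of the invariant.}
Choose an increasing cofinal sequence $(x_n)$ in $\Sigma$. As $A_0$ is stable, there are projections $p_1\le p_2\le\cdots$ in $A_0$ with $[p_n]=x_n$. Let $A$ be the closure of $\bigcup_np_nA_0p_n$.

This is a hereditary sub-C*-algebra, so it is nuclear and $\JS$-stable, and has real rank zero. It is full because $\Sigma$ generates $M$, and hence $V(A)=M$. The classes of projections in $A$ are exactly those dominated by some $x_n$, so $\Sigma(A)=\Sigma$. If $\Sigma=\{x\mid x\le e\}$, take the sequence $(p_n)$ to be constant, of class $e$.

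Finally, every ideal of $A_0$ is generated by its projections, and hence by projections of $B$. So it has the form $J\rtimes\Z$. Thus every ideal and every quotient of $A$ is stably isomorphic to the crossed product of an AF algebra by $\Z$, and satisfies the UCT.
\end{proof}

\section{The class of monoids obtained is much larger than the class of dimension monoids}

Two large families of countable conical refinement monoids are automatically pure. The first consists of those in which multiplication by each positive integer is bijective; no cancellation is assumed. The second consists of those in which $2x\le x$ for all $x$. Indeed, in this case $x\le ny$ implies $x\le y$, and $x=2x+z$ implies $x=3x+2z$.

Finite and infinite behaviour can also be interlaced. Let $T$ be a countable totally ordered set, and let $M_t$, $t\in T$, be non-zero countable pure monoids. On
\[
M=\{0\}\sqcup\bigsqcup_{t\in T}(M_t\setminus\{0\})
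\]
keep the given addition within each $M_t$, and put $x+y=y$ when $x$ lies at a lower level than $y$. Regard $0$ as lying below every level.

This monoid is conical, almost unperforated and weakly divisible. To see that it has refinement, consider an equation $x_1+x_2=y_1+y_2$ whose common value lies at level $t$. If all four terms lie at level $t$, refine in $M_t$. Otherwise we may suppose that $x_1$ lies below $t$, and that $y_2$ lies at level $t$. Then
\[
\begin{pmatrix}x_1&0\\y_1&y_2\end{pmatrix}\qquad\text{or}\qquad\begin{pmatrix}0&x_1\\y_1&x_2\end{pmatrix}
\]
is a refinement, according as $y_1$ lies at level $t$ or below it.

For example, take $T=\Q$. For a dense set of levels let $M_t=\{0\}\cup(\Q_{>0}\times\Z/2)$, and for the remaining levels, also dense, let $M_t=\{0,\infty\}$. Theorem \ref{main} gives a nuclear algebra of real rank zero whose ideals form a chain. Its stably finite simple subquotients, which have torsion in $K_0$, and its purely infinite simple subquotients both occur densely along the chain.

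\begin{remark}
Weak divisibility cannot simply be omitted from the list of sufficient conditions. Apply the preceding construction to two copies of $\N$. The result is the almost unperforated conical refinement monoid generated by $a$ and $b$ with the relation $a+b=a$. Suppose that this were $V(A)$, with $A$ of real rank zero, and let $I$ be the ideal corresponding to $\N b$. Then $V(A/I)=\N$, so that $A/I$ would be elementary and $K_1(A/I)=0$. The map $\Z=K_0(I)\to K_0(A)$ would be injective, whereas it sends $b$ to $0$.

Theorem \ref{main} does not decide which monoids occur for algebras that are not $\JS$-stable. Nor does it prescribe $K_1$, which is torsion free for the algebras constructed here.
\end{remark}

\end{document}
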